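\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\DHm}{\mathrm{DH}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
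\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\title[Extension of valuations and instability of Fano manifolds]
{Extension of valuations, multiplier ideal sheaves and a restriction theorem for unstable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Fano complete intersection in a Fano manifold $V$, cut out by divisors proportional to $-K_V$. We lift the divisorial valuations of $X$ canonically to $V$, with explicit log discrepancies. We prove that every section on $X$ has a single extension which keeps its vanishing order along all of them. When the index of $X$ is at most the degrees of its equations, this bounds the infima of the Ricci-Calabi functional and of the H-functional on $X$ by those on $V$.
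\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a Fano manifold $Y$ and a K\"ahler metric $\omega \in c_1(Y)$. Write $dV_\omega$ for the volume form of mass one, and define the Ricci potential by $\Ric\omega-\omega=dd^c\rho$ and $\int_Y e^\rho dV_\omega=1$. The numbers
\begin{equation}\label{infima}
\sR(Y):=\inf_\omega \int_Y (e^\rho-1)^2\,dV_\omega, \qquad
\sH(Y):=\inf_\omega \int_Y \rho e^\rho\, dV_\omega
\end{equation}
measure the failure of the K\"ahler-Einstein equation. Hisamoto \cite{His23} and Dervan-Sz\'ekelyhidi \cite{DS20} identified them with the optimal weights of destabilizing degenerations. See \cite{Xia21}, \cite{His26} for the counterpart for the Calabi functional. The optimal degeneration for $\sH$ is unique and algebraic by \cite{CSW18}, \cite{HL24}, \cite{BLXZ23}. A third measurement is the stability threshold $\delta(Y)$ of \cite{FO18}, \cite{BJ20}. The number $\min\{1,\delta(Y)\}$ is the greatest lower bound of the Ricci curvature \cite{BBJ21}, \cite{CRZ19}.

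These results are modelled on the Harder-Narasimhan filtration of a vector bundle. A basic part of the theory for bundles consists of restriction theorems, such as \cite{MR82} and \cite{Lan04}, which bound the instability on a hypersurface by that on the ambient variety. The purpose of this paper is to prove a theorem of this kind for Fano manifolds themselves. The difficulty is that a destabilizer of a submanifold has no evident reason to extend to a destabilizer of the ambient manifold.

We work in the following setting. The ambient space $V$ is a Fano manifold of dimension $m$, and $L$ is an ample line bundle with $-K_V=aL$, $a\in\N$. Sections $F_j\in H^0(V,d_jL)$, $1\leq j\leq c$, cut out a smooth subscheme $X$ of dimension $n=m-c\geq 1$. We put
\begin{equation}\label{setting}
|d|:=d_1+\cdots+d_c,\qquad r:=a-|d|,\qquad \kappa:=\min\{r,d_1,\dots,d_c\}
\end{equation}
and assume $r>0$. Thus $X$ is Fano with $-K_X=rL|_X$, and we call $r$ its index. No genericity is assumed. We write $A_X$ and $A_V$ for the log discrepancies.

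\begin{thmA}[simultaneous extension]
There is a canonical map $w\mapsto \hat w$ from the divisorial valuations of $X$ to those of $V$, which preserves the centers and satisfies
\begin{equation*}
\hat w(F_j)=\frac{d_j}{\kappa}A_X(w),\qquad
A_V(\hat w)=\Big(1+\frac{|d|}{\kappa}\Big)A_X(w),
\end{equation*}
with the following property. For every $k\geq 0$, every nonzero $s\in H^0(X,kL)$ has an extension $\tilde s\in H^0(V,kL)$ such that
\begin{equation*}
\hat w(\tilde s)=w(s)\qquad\text{for all divisorial valuations $w$ of $X$.}
\end{equation*}
\end{thmA}

Extending a given section is easy if one allows the weights of the $F_j$ to be large and to depend on the section. The log discrepancy is then too large to be of use. The content of Theorem A is the precise weight, which cannot be lowered in general (Remark \ref{sharp}), and the fact that one extension serves for all valuations.

If $\kappa=r$, the rescaled valuation $\frac ra\hat w$ has the same log discrepancy as $w$. Theorem A then says that all the singularities of an anticanonical $\Q$-divisor on $X$ are reproduced by one anticanonical $\Q$-divisor on $V$. It also determines the Duistermaat-Heckman measure of $\hat w$. This leads to the restriction theorem.

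\begin{thmB}[restriction theorem]
Assume $r\leq d_j$ for all $j$. Then each of the three invariants
\begin{equation*}
I=\frac{\sR}{1+\sR},\qquad I=1-e^{-\sH},\qquad I=\frac1\delta-1
\end{equation*}
satisfies
\begin{equation*}
(\dim X+1)\,I(X)\leq(\dim V+1)\,I(V).
\end{equation*}
Moreover, Tian's invariants satisfy $\alpha(X)\geq\alpha(V)$.
\end{thmB}

For instance, Theorem B applies to every smooth divisor $X\sim_\Q-\lambda K_V$ with $\frac12\leq\lambda<1$. The first two inequalities are instances of one inequality which holds for every concave weight (Theorem \ref{concave}). We also extend the singularities of positive currents, and with them Nadel's multiplier subschemes (Corollary \ref{currents}).

Let us compare with earlier work. The method of Abban-Zhuang \cite{AZ22} goes in the opposite direction, estimating $\delta$ of a variety from below by linear series on a divisor. Arezzo-Della Vedova \cite{AD11} compute the Futaki invariant for those degenerations of a complete intersection which are induced by automorphisms of the ambient manifold. In Theorem A the valuation on $X$ is arbitrary, and $V$ need not have any automorphism. Our computation of the Duistermaat-Heckman measure parallels the one for projective cones in \cite{ZZ22}, where the extension is supplied by the cone structure.

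In the special case $\delta(V)\geq 1$, Theorem B gives the K-semistability of $X$. For $V=\P^m$ this may be compared with the K-stability of smooth hypersurfaces with $r\geq3$ and $n\geq r^3$ \cite{AZ23}, of smooth quartics \cite{LX26}, and of general complete intersections other than linear spaces and quadrics \cite{CDD26}. Our main concern is the comparison for an arbitrary, possibly unstable, $V$. We do not settle the K-stability of smooth complete intersections of large index. For general $V$ some bound on the index is necessary in Theorem B (Remark \ref{large index}).

The main step of the proof is the construction of a global substitute for the normal derivative $\partial s/\partial F_j$. Local derivatives exist near $X$, and their differences are tangential derivatives of $s$. By a logarithmic version of the inclusion of the Jacobian ideal in a multiplier ideal, due to Ein-Lazarsfeld-Smith-Varolin \cite{ELSV04}, these differences lie in a multiplier ideal sheaf. Nadel's vanishing theorem glues the local derivatives, with an error controlled along every valuation. Taylor's formula then removes from an extension the terms of too small weight.

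\section{Preliminary}

\subsection{Valuations and multiplier ideal sheaves}

We work over the complex numbers. A {\em divisorial valuation} of a smooth variety $Y$ is $v=b\ord_E$, where $b\in\Q_{>0}$ and $E$ is a prime divisor on a smooth birational model $Y'\to Y$. Its log discrepancy is $A_Y(v)=b(1+\ord_EK_{Y'/Y})$. We evaluate $v$ on sections of a line bundle by using a frame at the generic point of its center.

The following estimate is a logarithmic form of the argument in \cite{ELSV04}, Section 4.

\begin{lem}\label{derivative}
Let $\Delta$ be a reduced simple normal crossing divisor, possibly zero, on a smooth variety $U$. Let $\zeta$ be a regular vector field tangent to $\Delta$. For every regular function $g$ and every divisorial valuation $v$ with a center on $U$ we have
\begin{equation*}
v(\zeta g)\geq v(g)-A_U(v)+v(\Delta).
\end{equation*}
\end{lem}

\begin{proof}
We may assume $v=\ord_E$ and $g\neq0$. Let $\Omega$ be a local generator of $K_U+\Delta$. It has order $A_U(v)-v(\Delta)-1$ along $E$. The contraction $\iota_\zeta\Omega$ is a logarithmic form of $(U,\Delta)$, so its pull-back is logarithmic at the generic point of $E$. The same holds for $dg/g$. Hence
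\begin{equation*}
\frac{\zeta g}{g}\,\Omega=\frac{dg}{g}\wedge\iota_\zeta\Omega
\end{equation*}
has at most a simple pole along $E$. This is the asserted inequality.
\end{proof}

We use Nadel's vanishing theorem in the following form.

\begin{prop}\label{Nadel}
Let $0\neq s\in H^0(V,kL)$, and let $\fa\neq0$ be an ideal sheaf such that $\fa\otimes\cO_V(ML)$ is globally generated, $M>0$. For $\sigma\in\Q_{>0}$, let $\cJ$ be the sheaf of regular functions $g$ such that
\begin{equation}\label{ideal}
v(g)\geq v(s)+\frac{\sigma}{M}v(\fa)-A_V(v)
\end{equation}
for every divisorial $v$ with a center on the domain of $g$. Then $H^1(V,\cJ\otimes\cO_V(lL))=0$ whenever $l+a\geq k+\sigma$.
\end{prop}

\begin{proof}
Take a log resolution of $s$ and $\fa$. A simple normal crossing divisor with coefficients at most one is log canonical, so it suffices to impose (\ref{ideal}) for the prime divisors on this resolution. Only finitely many of these conditions are nontrivial. Therefore, for small rational $\e>0$, the sheaf $\cJ$ is the multiplier ideal sheaf of $(s)^{1-\e}\cdot\fa^{(1-\e)\sigma/M}$. The class $lL-K_V-(1-\e)(k+\sigma)L$ is ample, so Nadel's theorem applies (\cite{Nad90}, \cite{Laz04}, Section 9.4).
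\end{proof}

\subsection{Duistermaat-Heckman measures and test configurations}

Let $Y$ be a Fano manifold with $-K_Y=bL$ and let $v$ be a divisorial valuation. A basis $s_1,\dots,s_{N_k}$ of $H^0(Y,kL)$ is {\em compatible} with $v$ if $v(\sum c_ls_l)=\min_{c_l\neq0}v(s_l)$ for all constants $c_l$. Such bases exist. By \cite{BC11} the weak limit
\begin{equation}\label{measure}
\nu_v:=\lim_{k\to\infty}\frac1{N_k}\sum_{l}\delta_{\,bv(s_l)/k-A_Y(v)}
\end{equation}
exists, and the supports of these measures are uniformly bounded. Multiplying $v$ by a constant dilates $\nu_v$ by the same constant. The barycenter of $\nu_v$ is $S(v)-A_Y(v)$, where $S$ is the expected vanishing order of $-K_Y$. The formula $\delta=\inf A/S$ of \cite{BJ20} therefore reads
\begin{equation}\label{delta}
\frac1{\delta(Y)}-1=\sup_v\frac1{A_Y(v)}\int_\R\lambda\,d\nu_v(\lambda).
\end{equation}

We recall some facts from \cite{BHJ17}. A normal ample test configuration $(\cX,\cL)$ of $(Y,-K_Y)$ defines a filtration $\cF$ of $H^0(Y,-kK_Y)$ for divisible $k$. The jumping numbers divided by $k$ equidistribute to a probability measure $\DHm$. Its barycenter is $E^\NA(\cX,\cL)$ and its standard deviation is $\|(\cX,\cL)\|_2$. We have $D^\NA=L^\NA-E^\NA$, where, for $k$ sufficiently divisible,
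\begin{equation}\label{LNA}
L^\NA=\inf_v\big(A_Y(v)+\phi(v)\big),\qquad
\phi(v)=\frac1k\max\big\{\lambda-v(s): 0\neq s\in\cF^\lambda H^0(Y,-kK_Y)\big\}.
\end{equation}
Here $v$ is divisorial or trivial. For the trivial valuation we set $A_Y(v)=0$ and $\nu_v=\delta_0$.

\begin{thm}[\cite{His23}, Theorems A and B; \cite{DS20}]\label{moment-weight}
For every Fano manifold $Y$,
\begin{equation*}
\sqrt{\sR(Y)}=\sup_{(\cX,\cL)}\frac{\max\{0,-D^\NA(\cX,\cL)\}}{\|(\cX,\cL)\|_2},\qquad
\sH(Y)=\sup_{(\cX,\cL)}\Big[-L^\NA-\log\int_\R e^{-\lambda}\,d\DHm\Big].
\end{equation*}
The first supremum is taken over the test configurations of nonzero norm.
\end{thm}

\section{Construction of the valuations and normal derivatives}

From now on $V$ and $X$ are as in (\ref{setting}). We write $R_k=H^0(V,kL)$ and $\bar R_k=H^0(X,kL)$. By Kodaira vanishing, $H^i(V,kL)=0$ for $0<i<m$ and all integers $k$. The Koszul complex of $F_1,\dots,F_c$ then gives
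\begin{equation}\label{quotient}
\bar R=R/(F_1,\dots,F_c).
\end{equation}
In particular $X$ is connected.

\subsection{Canonical extension of a valuation}

A {\em chart} consists of an affine open set $U\subset V$ meeting $X$, a frame $e$ of $L$ on $U$, and functions $z_1,\dots,z_n$ which together with $f_j:=F_j/e^{d_j}$ define an \'etale map $U\to\A^m$. Since $X$ is smooth, it is covered by finitely many charts. We write $\partial_j=\partial/\partial f_j$. A function $g\in\cO(U)$ has the Taylor expansion
\begin{equation*}
g=\sum_{J\in\N^c}g_Jf^J,\qquad g_J:=\frac1{J!}\partial^Jg\big|_{X\cap U}.
\end{equation*}
Let $w$ be a divisorial valuation of $X$ whose center meets $U$. For $\tau\in\Q_{>0}$ put
\begin{equation}\label{Gauss}
w_\tau(g):=\min_J\big(w(g_J)+\tau\,d\cdot J\big),\qquad d\cdot J:=\sum_jd_jJ_j.
\end{equation}
The same formula defines $w_\tau$ on $\cO(X\cap U)[[f]]$.

The fiber product of $U$ and $(X\cap U)\times\A^c$ over $\A^m$ is \'etale over both. Along the diagonal copy of $X\cap U$ it identifies their formal neighborhoods, and this identification is the Taylor expansion. If $w=b\ord_E$, then $w_\tau$ corresponds to the monomial valuation with weights $b,\tau d_1,\dots,\tau d_c$ along $E\times\A^c$ and the coordinate hyperplanes. Hence $w_\tau$ is a divisorial valuation of $V$ with the same center as $w$, and
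\begin{equation}\label{discrepancy}
w_\tau(F_j)=\tau d_j,\qquad A_V(w_\tau)=A_X(w)+\tau|d|.
\end{equation}
From the definition, and from Lemma \ref{derivative} on $X\cap U$, we get
\begin{equation}\label{drops}
w_\tau(\partial_jg)\geq w_\tau(g)-\tau d_j,\qquad
w_\tau\Big(\frac{\partial g}{\partial z_l}\Big)\geq w_\tau(g)-A_X(w).
\end{equation}

Let $(U',e',z')$ be another chart, with $e'=he$. Then $f_j=h^{d_j}f'_j$, so on $U\cap U'$
\begin{equation}\label{transition}
\zeta_i:=\partial_i-h^{-d_i}\partial_i'\qquad\text{satisfies}\qquad\zeta_i(f_j)\in(f_j)\quad\text{for all }j.
\end{equation}

\begin{lem}
If $\tau\geq A_X(w)/\kappa$, then $w_\tau$ does not depend on the chart.
\end{lem}

\begin{proof}
By (\ref{transition}), $\partial_i'$ is a combination of $\partial_i$, the $f_j\partial_j$ and the $\partial/\partial z_l$, with regular coefficients. Since $A_X(w)\leq\tau d_i$, it follows from (\ref{drops}) that $w_\tau(\partial_i'g)\geq w_\tau(g)-\tau d_i$. The Taylor coefficients in the second chart therefore satisfy
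\begin{equation*}
w(g'_J)\geq w_\tau\big((\partial')^Jg\big)\geq w_\tau(g)-\tau\,d\cdot J.
\end{equation*}
Thus $w'_\tau\geq w_\tau$ on $\cO(U\cap U')$. Equality follows by symmetry.
\end{proof}

\begin{dfn}
The canonical extension of $w$ is $\hat w:=w_\tau$ with $\tau=A_X(w)/\kappa$.
\end{dfn}

By (\ref{discrepancy}) it has the numerical properties stated in Theorem A.

\subsection{Global normal derivatives}

For a section $s=ge^k$ in a chart we write $\partial_is:=(\partial_ig)e^{k-d_i}$. This local section depends on the chart. The next proposition replaces it by a global one.

\begin{prop}\label{key}
For every $s\in R_k$ and $1\leq i\leq c$ there is $s'\in R_{k-d_i}$ such that
\begin{equation*}
w_\tau(s'-\partial_is)\geq w_\tau(s)-\tau d_i+\big(\kappa\tau-A_X(w)\big)
\end{equation*}
for every divisorial valuation $w$ of $X$, every rational $\tau\geq A_X(w)/\kappa$, and every chart meeting the center of $w$.
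\end{prop}

\begin{proof}
If $s=0$ take $s'=0$. Otherwise put
\begin{equation*}
M:=d_1\cdots d_c,\qquad\fa:=\big(F_1^{M/d_1},\dots,F_c^{M/d_c}\big),\qquad\sigma:=|d|-d_i+\kappa>0,
\end{equation*}
and let $\cJ$ be the ideal sheaf (\ref{ideal}). The inequalities $\kappa\leq d_i$ and $\kappa\leq r$ give
\begin{equation}\label{sigma}
\sigma\leq|d|,\qquad\sigma\leq a-d_i.
\end{equation}
The first will be used for the local estimate and the second for the vanishing.

Cover $V$ by all the charts $U_p$ and by $U_0:=V\setminus X$. On a chart let $\eta_p$ be the local section $\partial_is$, and let $\eta_0:=0$. We claim that $\eta_p-\eta_q$ is a section of $\cJ\otimes\cO_V((k-d_i)L)$.

We may assume $p\neq0$. Write $s=ge^k$ in the frame of $U_p$. In this frame
\begin{equation*}
\eta_p-\eta_q=\zeta g+\beta g
\end{equation*}
for a regular vector field $\zeta$ and a regular function $\beta$ on $U_p\cap U_q$. If $q=0$, then $\zeta=\partial_i$. Otherwise $\zeta$ is the vector field $\zeta_i$ of (\ref{transition}).

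Let $v$ be a divisorial valuation with a center on $U_p\cap U_q$. If the center is not contained in $X$, then $v(\fa)=0$, and (\ref{ideal}) follows from Lemma \ref{derivative} with $\Delta=0$. If the center is contained in $X$, then $q\neq0$. In this case $\zeta$ is tangent to the simple normal crossing divisor $\Delta=\{f_1\cdots f_c=0\}$ of $U_p\cap U_q$. Lemma \ref{derivative} and the inequality $A_V(v)\geq v(\Delta)$ give
\begin{equation*}
v(\zeta g+\beta g)\geq v(s)-A_V(v)+\sum_jv(f_j).
\end{equation*}
Since $v(f_j)\geq d_jv(\fa)/M$, the last sum is at least $|d|v(\fa)/M\geq\sigma v(\fa)/M$. This proves the claim.

By (\ref{sigma}) and Proposition \ref{Nadel} we have $H^1(V,\cJ\otimes\cO_V((k-d_i)L))=0$. The first \v{C}ech cohomology of any open cover injects into $H^1$. Hence there are sections $\xi_p$ of this sheaf on $U_p$ with $\eta_p-\eta_q=\xi_p-\xi_q$. The $\eta_p-\xi_p$ glue to a section $s'\in R_{k-d_i}$.

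On a chart we have $s'-\partial_is=-\xi_p$. Apply (\ref{ideal}) to $v=w_\tau$, for which $v(\fa)=M\tau$. By (\ref{discrepancy}),
\begin{equation*}
w_\tau(\xi_p)\geq w_\tau(s)+\sigma\tau-A_X(w)-\tau|d|
=w_\tau(s)-\tau d_i+\kappa\tau-A_X(w).\qedhere
\end{equation*}
\end{proof}

The proposition includes the case $k<d_i$, where necessarily $s'=0$.

\section{Proof of the extension theorem}

\subsection{Improving an extension}

Fix $0\neq s\in\bar R_k$. The construction of $\hat w$ commutes with scaling, so it is enough to treat the set $W$ of divisorial valuations of $X$ with $A_X(w)=1$. The log canonical threshold of $s$ is positive. Hence there is an integer $C\geq2$ such that
\begin{equation}\label{C}
w(s)\leq C\qquad\text{for all }w\in W.
\end{equation}
Put $\tau_0:=1/\kappa$. For rational $\tau\geq\tau_0$ define
\begin{equation*}
\Lambda_\tau:=\big\{g\in R_k:\ g|_X=s,\ \ w_\tau(g)\geq w(s)\text{ for all }w\in W\big\}.
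\end{equation*}
This is an affine subspace of $R_k$, possibly empty, which increases with $\tau$. The term $J=0$ in (\ref{Gauss}) shows that $w_\tau(g)=w(s)$ for $g\in\Lambda_\tau$. Thus we have to prove $\Lambda_{\tau_0}\neq\emptyset$. By (\ref{quotient}) the section $s$ has an extension, and by (\ref{C}) every extension lies in $\Lambda_C$.

\begin{lem}\label{improve}
If $\tau>\tau_0$ and $\Lambda_\tau\neq\emptyset$, then $\Lambda_{\tau'}\neq\emptyset$ for $\tau':=\tau-(\tau-\tau_0)/C$.
\end{lem}

\begin{proof}
Put $\gamma:=\kappa\tau-1>0$. Take $g\in\Lambda_\tau$ and fix $i$. Set $g^{(0)}:=g$, and let $g^{(p+1)}\in R_{k-(p+1)d_i}$ be the section which Proposition \ref{key} associates with $g^{(p)}$. These sections do not depend on $w$, and they vanish for large $p$. For every $w\in W$, in any chart meeting its center, we claim
\begin{equation}\label{iterate}
w_\tau\big(g^{(p)}-\partial_i^pg\big)\geq w(s)-p\tau d_i+\gamma\qquad(p\geq0).
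\end{equation}
This is trivial for $p=0$. If it holds for $p$, then $w_\tau(g^{(p)})\geq w(s)-p\tau d_i$ by (\ref{drops}). We write
\begin{equation*}
g^{(p+1)}-\partial_i^{p+1}g=\big(g^{(p+1)}-\partial_ig^{(p)}\big)+\partial_i\big(g^{(p)}-\partial_i^pg\big).
\end{equation*}
Proposition \ref{key} applied to the first term, and (\ref{drops}) applied to the second, give (\ref{iterate}) for $p+1$.

Now consider the finite sum
\begin{equation*}
P_ig:=\sum_{p\geq0}\frac{(-F_i)^p}{p!}g^{(p)}\in R_k,
\end{equation*}
which again extends $s$. In the ring of formal series, $\sum_p(-f_i)^p\partial_i^pg/p!$ is the series $g|_{f_i=0}$ obtained by deleting all terms divisible by $f_i$. Hence (\ref{iterate}) gives
\begin{equation*}
w_\tau\big(P_ig-g|_{f_i=0}\big)\geq w(s)+\gamma.
\end{equation*}
Deleting terms does not decrease $w_\tau$. In particular $P_ig\in\Lambda_\tau$, and we may apply the construction for $i=1,\dots,c$ in turn. We obtain an extension $h$ of $s$ whose Taylor coefficients satisfy
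\begin{equation}\label{gain}
w(h_J)+\tau\,d\cdot J\geq w(s)+\gamma\qquad\text{for all }J\neq0\text{ and }w\in W.
\end{equation}

It remains to check that $w(h_J)+\tau'd\cdot J\geq w(s)$ for $J\neq0$. If $d\cdot J\geq\kappa C$, this follows from (\ref{C}), since $w(h_J)\geq0$ and $\tau'\geq1/\kappa$. If $d\cdot J<\kappa C$, then
\begin{equation*}
(\tau-\tau')\,d\cdot J\leq\kappa(\tau-\tau_0)=\gamma,
\end{equation*}
and it follows from (\ref{gain}). Thus $h\in\Lambda_{\tau'}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Start with $\tau=C$ and iterate Lemma \ref{improve}. Each step multiplies $\tau-\tau_0$ by $1-1/C$, so $\Lambda_\tau\neq\emptyset$ for every rational $\tau>\tau_0$. As $\tau$ decreases to $\tau_0$, these nonempty affine subspaces of the finite-dimensional space $R_k$ decrease, and hence they stabilize. Let $\tilde s$ belong to all of them. Letting $\tau\to\tau_0$ in each inequality $w(\tilde s_J)+\tau\,d\cdot J\geq w(s)$, we obtain $\tilde s\in\Lambda_{\tau_0}$.
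\end{proof}

\begin{rem}\label{sharp}
Let $X\subset\P^2$ be a conic, so that $d_1=2$ and $\kappa=r=1$. Let $w=\ord_x$ for a point $x\in X$, and let $y$ be the equation of the tangent line at $x$. Then $w(y|_X)=2$, and $y$ is the only extension of $y|_X$. In any chart around $x$ the derivative $\partial_1y$ does not vanish at $x$, so $w_\tau(y)\leq2\tau$. Thus the conclusion of Theorem A fails for every $\tau<A_X(w)/\kappa$.
\end{rem}

\subsection{The filtration of the extended valuation}

Fix $w$. For each $k$ choose a basis $(s_{k,l})_l$ of $\bar R_k$ compatible with $w$, and extensions $\tilde s_{k,l}$ as in Theorem A.

\begin{prop}\label{basis}
The sections $F^J\tilde s_{k',l}$ with $k'+d\cdot J=k$ form a basis of $R_k$ compatible with $\hat w$, and
\begin{equation*}
\hat w\big(F^J\tilde s_{k',l}\big)=w(s_{k',l})+(k-k')\frac{A_X(w)}{\kappa}.
\end{equation*}
\end{prop}

\begin{proof}
The formula follows from Theorem A. The sections span $R_k$ by (\ref{quotient}) and induction on $k$. It remains to show that a nontrivial linear combination of those sections which have a given value $N$ again has value $N$. Among the multi-indices which occur, choose $J_0$ with the smallest sum of entries. The Taylor coefficient of $f^{J_0}$ in the combination is a nontrivial combination of sections $s_{k-d\cdot J_0,l}$, each of $w$-value $N-(d\cdot J_0)A_X(w)/\kappa$. By compatibility it has this same value. We conclude by (\ref{Gauss}).
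\end{proof}

Let $B$ be the probability measure on $[0,1]$ with density proportional to $\theta^n(1-\theta)^{c-1}$. Its barycenter is
\begin{equation}\label{q}
q:=\int_0^1\theta\,dB(\theta)=\frac{n+1}{m+1}.
\end{equation}
To the basis element $F^J\tilde s_{k',l}$ with $k'>0$ attach the pair
\begin{equation*}
\theta=\frac{k'}{k},\qquad\lambda=\frac{r\,w(s_{k',l})}{k'}-A_X(w).
\end{equation*}

\begin{lem}\label{equidistribution}
As $k\to\infty$, the pairs $(\theta,\lambda)$ equidistribute to $B\otimes\nu_w$.
\end{lem}

\begin{proof}
As $k'\to\infty$, $\dim\bar R_{k'}$ is asymptotic to a constant times $k'^n$, and the numbers $\lambda$ in degree $k'$ equidistribute to $\nu_w$ by (\ref{measure}). Bounded values of $k'$ contribute a negligible proportion. Thus, for a continuous test function, the sum over $J$ is asymptotic to a Riemann sum in $x=J/k$ over the simplex $\{x\in\R_{\geq0}^c:d\cdot x\leq1\}$, with weight $(1-d\cdot x)^n$. The image of this weighted measure under $\theta=1-d\cdot x$ is proportional to $B$.
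\end{proof}

\section{Comparison of the optimal destabilizers}

\subsection{Valuative form of the moment-weight equalities}

For a Fano manifold $Y$ and a concave function $G\colon\R\to\R$ with $G(0)=0$, put
\begin{equation*}
I_G(Y):=\sup_v\int_\R G\,d\nu_v\geq0,
\end{equation*}
where $v$ is divisorial or trivial. We first rewrite Theorem \ref{moment-weight} in these terms. The formula for $\sH$ is known from \cite{HL24}. The truncation in the formula for $\sR$ is the one found by Yao \cite{Yao22} in the toric case.

\begin{prop}\label{valuative}
Put $G_1(\lambda)=1-\max\{1-\lambda,0\}^2$ and $G_2(\lambda)=1-e^{-\lambda}$. Then
\begin{equation*}
I_{G_1}(Y)=\frac{\sR(Y)}{1+\sR(Y)},\qquad I_{G_2}(Y)=1-e^{-\sH(Y)}.
\end{equation*}
\end{prop}

\begin{proof}
For a probability measure $\nu$ with barycenter $\mu>0$ and standard deviation $\varsigma$ we have
\begin{equation}\label{quadratic}
\sup_{t>0}\int_\R(2t\lambda-t^2\lambda^2)\,d\nu=\frac{\mu^2}{\mu^2+\varsigma^2}.
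\end{equation}

Let $(\cX,\cL)$ be a test configuration. Adding a multiple of the central fiber to $\cL$ does not change the expressions in Theorem \ref{moment-weight}, so we may assume $L^\NA=0$. Given $\e>0$, choose $v$ with $A_Y(v)+\phi(v)\leq\e$. By (\ref{LNA}), every nonzero $s\in\cF^\lambda H^0(Y,-kK_Y)$ satisfies
\begin{equation*}
\frac\lambda k-\e\leq\frac{v(s)}k-A_Y(v).
\end{equation*}
Hence $\int G(t(\lambda-\e))\,d\DHm\leq\int G\,d\nu_{tv}\leq I_G(Y)$ for non-decreasing $G$ and rational $t>0$. By continuity,
\begin{equation*}
\int_\R G(t\lambda)\,d\DHm\leq I_G(Y)\qquad\text{for all }t>0.
\end{equation*}
For $G=G_2$ and $t=1$, Theorem \ref{moment-weight} gives $1-e^{-\sH}\leq I_{G_2}$. For $G=G_1$ we use $2\lambda-\lambda^2\leq G_1(\lambda)$ and (\ref{quadratic}). Since the barycenter of $\DHm$ is $-D^\NA$, we get $\sR/(1+\sR)\leq I_{G_1}$.

Conversely, fix a divisorial $v$ and $T\in\{1,\infty\}$. Consider the multiplicative filtration whose piece of integer level $\lambda$ in $H^0(Y,-kK_Y)$ is
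\begin{equation*}
\{s:v(s)\geq\lambda+kA_Y(v)\}\quad\text{if }\lambda\leq kT,\qquad 0\quad\text{otherwise.}
\end{equation*}
Let $(\cX_p,\cL_p)$ be the normalization of the test configuration generated by its part of degree $p$, for $p$ large and divisible. By the approximation theorem for filtrations \cite{BC11}, the measures $\DHm_p$ converge, with uniformly bounded supports, to the image of $\nu_v$ under $\lambda\mapsto\min\{\lambda,T\}$. By construction $\phi_p(v)\leq-A_Y(v)$, so $L^\NA(\cX_p,\cL_p)\leq0$.

Take $T=\infty$. Theorem \ref{moment-weight} gives $\int e^{-\lambda}\,d\DHm_p\geq e^{-\sH}$, and in the limit $\int G_2\,d\nu_v\leq1-e^{-\sH}$.

Take $T=1$. The barycenter and the standard deviation of $\DHm_p$ satisfy
\begin{equation*}
\mu_p\leq-D^\NA(\cX_p,\cL_p)\leq\sqrt{\sR}\,\varsigma_p.
\end{equation*}
This also holds if $\varsigma_p=0$, because the test configuration is then trivial \cite{BHJ17}. It follows that $\int(2\lambda-\lambda^2)\,d\DHm_p\leq\sR/(1+\sR)$, by (\ref{quadratic}) if $\mu_p>0$ and trivially otherwise. The left-hand side converges to $\int G_1\,d\nu_v$.
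\end{proof}

\subsection{Proof of the restriction theorem}

In this subsection we assume $r\leq d_j$ for all $j$, that is, $\kappa=r$. Put $\iota(w):=\frac ra\hat w$. By Theorem A,
\begin{equation}\label{same A}
A_V(\iota(w))=\frac ra\Big(1+\frac{|d|}r\Big)A_X(w)=A_X(w).
\end{equation}

\begin{thm}\label{concave}
For every divisorial valuation $w$ of $X$, the measure $\nu_{\iota(w)}$ is the image of $B\otimes\nu_w$ under $(\theta,\lambda)\mapsto\theta\lambda$. Consequently, for every concave $G$ with $G(0)=0$,
\begin{equation*}
(n+1)\,I_G(X)\leq(m+1)\,I_G(V).
\end{equation*}
\end{thm}

\begin{proof}
We compute (\ref{measure}) on $V$ with the basis of Proposition \ref{basis}. Since $\kappa=r$,
\begin{equation*}
\frac ak\,\iota(w)\big(F^J\tilde s_{k',l}\big)-A_V(\iota(w))
=\frac{r\,w(s_{k',l})+(k-k')A_X(w)}k-A_X(w)=\theta\lambda.
\end{equation*}
The first assertion now follows from Lemma \ref{equidistribution}. Concavity gives $G(\theta\lambda)\geq\theta G(\lambda)$ for $\theta\in[0,1]$. By (\ref{q}) we obtain $\int G\,d\nu_{\iota(w)}\geq q\int G\,d\nu_w$. It remains to take the supremum over $w$.
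\end{proof}

\begin{proof}[Proof of Theorem B]
The inequalities for $\sR$ and $\sH$ follow from Theorem \ref{concave} and Proposition \ref{valuative}. The barycenter of $\nu_{\iota(w)}$ is $q$ times that of $\nu_w$. Together with (\ref{same A}) and (\ref{delta}), this gives the inequality for $\delta$.

Finally let $\Gamma\sim_\Q-K_X$ be an effective $\Q$-divisor. Write $\Gamma=\frac rk\dv(s)$ with $s\in\bar R_k$, and put $\tilde\Gamma:=\frac ak\dv(\tilde s)\sim_\Q-K_V$. By Theorem A,
\begin{equation}\label{same order}
\iota(w)(\tilde\Gamma)=w(\Gamma)\qquad\text{for all }w.
\end{equation}
With (\ref{same A}) this yields $\lct(V;\tilde\Gamma)\leq\lct(X;\Gamma)$. Tian's invariant is the infimum of these thresholds, so $\alpha(V)\leq\alpha(X)$.
\end{proof}

Because (\ref{same order}) holds for all $w$ at once, it passes to transcendental singularities. For a closed positive $(1,1)$-current $T$ and $v=b\ord_E$, let $v(T)$ be $b$ times the generic Lelong number along $E$ of the pull-back of $T$.

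\begin{cor}\label{currents}
Assume $r\leq d_j$ for all $j$. For every closed positive current $T\in c_1(X)$ there is a closed positive current $\tilde T\in c_1(V)$ such that $\iota(w)(\tilde T)\geq w(T)$ for all divisorial $w$. In particular, the zero locus of the multiplier ideal sheaf $\cJ(\tilde T)$ contains that of $\cJ(T)$.
\end{cor}

\begin{proof}
We use the standard properties of multiplier ideal sheaves collected in \cite{BBJ21}. There is $p_0$ such that $\cO_X(-(p+p_0)K_X)\otimes\cJ(pT)$ is globally generated for all $p\geq1$. A nonzero section $s_p$ of this sheaf satisfies $w(s_p)\geq p\,w(T)-A_X(w)$ for all $w$. Apply (\ref{same order}) to $\Gamma_p=\dv(s_p)/(p+p_0)$, and let $\tilde T$ be a weak limit of a subsequence of the currents $[\tilde\Gamma_p]\in c_1(V)$. Upper semicontinuity of Lelong numbers gives
\begin{equation*}
\iota(w)(\tilde T)\geq\liminf_{p\to\infty}w(\Gamma_p)\geq w(T).
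\end{equation*}
By the valuative criterion of integrability and the openness theorem, a point $x$ lies in the zero locus of $\cJ(T)$ if and only if $\sup_ww(T)/A_X(w)\geq1$. Here $w$ runs over the divisorial valuations whose center contains $x$. The same criterion holds on $V$. Since $\iota$ preserves centers and log discrepancies, the last assertion follows.
\end{proof}

\begin{rem}\label{large index}
The assumption on the index cannot be omitted from Theorem B. The Grassmannian $V=\mathrm{Gr}(2,5)$ is K\"ahler-Einstein, while its smooth hyperplane section, for which $r=4$ and $d_1=1$, is K-unstable \cite{Fuj17}.

Theorem A nevertheless gives a weaker comparison for every index. By Proposition \ref{basis} and Lemma \ref{equidistribution} we have $S(\hat w)/a=qS(w)/r+(1-q)A_X(w)/\kappa$. Hence
\begin{equation*}
\frac{q}{r\,\delta(X)}+\frac{1-q}{\kappa}\leq\frac{\kappa+|d|}{\kappa a\,\delta(V)}.
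\end{equation*}
For $\kappa=r$ this is the third inequality of Theorem B.
\end{rem}

\end{document}
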